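\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Parallel Derandomization Beyond the $\sqrt{\Delta}$ Barrier:\\ Edge Coloring with $\Delta+O(1)$ Colors in NC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Vizing's theorem, $\Delta+1$ colors suffice for the edges of any simple graph of maximum degree $\Delta$. How closely an algorithm of polylogarithmic depth can approach this bound is a question that goes back to Karloff and Shmoys (1987), and it was an early target of parallel derandomization [Motwani, Naor, Naor FOCS'89; Berger, Rompel FOCS'89]. The known algorithms guarantee only about $\Delta+\sqrt{\Delta}$ colors, even with arbitrary polynomial work.

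We give a deterministic algorithm with polynomial work and $\poly(\log n)$ depth that uses $\Delta+O(1)$ colors. Thus the chromatic index can be approximated within an additive constant in NC. The algorithm repeatedly flips a sparse pseudorandom set of Kempe chains, until many uncolored edges have short augmenting fans. Each round is analyzed with first and second moments only, so it can be derandomized over a sample space of polynomial size.
\end{abstract}

\section{Introduction and Related Work}
For maximal independent set (MIS), maximal matching, and vertex coloring, deterministic parallel algorithms have matched the sequential greedy guarantees since the 1980s. What remained was their work. Ghaffari and Grunau~\cite{GG25} brought it within a $\poly(\log\log n)$ factor of linear for the first two problems, and it is now linear for all three~\cite{GJ26,HM26}. Edge coloring is in a different position, because even the \emph{quality} of the known parallel solutions is far from the sequential one. This paper closes that gap up to an additive constant.

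\subsection{Context}
\paragraph{Parallel Model} We use the PRAM. The \emph{work} of an algorithm counts its operations, and its \emph{depth} is the length of the longest sequence of dependent operations. A problem is in NC if it has a deterministic algorithm with polynomial work and polylogarithmic depth. Graphs are simple, and logarithms are in base two.

\paragraph{State of the Art in Parallel Edge Coloring} A proper edge coloring needs at least $\Delta$ colors. Vizing~\cite{Viz64} showed that $\Delta+1$ suffice, and deciding between the two values is NP-hard~\cite{Hol81}. Sequentially, $\Delta+1$ colors can be achieved in randomized near-linear time~\cite{ABB25} and in deterministic almost-linear time~\cite{ABB26}. Bipartite graphs can be colored optimally in NC~\cite{LPV81}.

For general graphs, Karloff and Shmoys~\cite{KS87} gave two parallel algorithms. The first uses $\Delta+1$ colors in depth $\poly(\Delta\log n)$, and later work lowered the polynomial; see, e.g.,~\cite{LSH96}. The second is randomized, has polylogarithmic depth, and uses $\Delta+O(\Delta^{1/2+\eps})$ colors. It splits the vertices at random, colors the bipartite graph across the split, and recurses. Motwani, Naor, and Naor~\cite{MNN94} and Berger and Rompel~\cite{BR91} derandomized it. Sharper derandomizations of the Chernoff bound~\cite{GGR23,GG24} bring the excess down to $\sqrt{\Delta}\cdot\poly(\log n)$.

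An excess of $\sqrt{\Delta}$ is built into this approach, since degrees fluctuate by that much across a random split. We know of no published algorithm with polynomial work and polylogarithmic depth that uses $\Delta+o(\sqrt{\Delta})$ colors on all graphs.

\subsection{Our Results}
\begin{theorem}[\textbf{Edge Coloring Algorithm}]\label{thm:main}
There is an absolute constant $C$ and a deterministic parallel algorithm that, given any $n$-node graph of maximum degree at most $\Delta<n$, properly colors its edges with at most $\Delta+C$ colors, using $\poly(n)$ work and $\poly(\log n)$ depth.
\end{theorem}

The main ingredient completes a partial coloring whose uncolored edges are covered by a locally sparse set of vertices. It may recolor edges that are already colored.

\begin{theorem}[\textbf{Extension Algorithm}]\label{thm:ext}
There are absolute constants $s\le C$ such that the following holds. Let $q\ge C$, and let $G=(V,E)$ be an $n$-node graph of maximum degree at most $q-s$. Let $Y\subseteq V$ be such that every vertex has at most $D\ge1$ neighbors in $Y$. Given a proper partial $q$-coloring in which every uncolored edge has an endpoint in $Y$, we can deterministically compute a proper $q$-coloring of all edges, using $\poly(n+q)$ work and $D\cdot\poly(\log(n+q))$ depth.
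\end{theorem}

\paragraph{A note on the bounds} We do not reach $\Delta+1$ colors, since our argument needs each vertex to miss a large constant number of colors. The constant $C$ and the exponents in the work and depth are very large, and we have not tried to reduce them. In particular, the algorithm is not work-efficient.

\subsection{Our Technique in a Nutshell}
\paragraph{Warm up---One uncolored edge} Suppose that we have $q=\Delta+s$ colors and that an edge $yv$ is uncolored. We may give $yv$ a color $c$ that is missing at $v$, provided that we uncolor the edge $yz$ of color $c$. We can then repeat with $yz$. These moves form a digraph on the edges at $y$, with $s$ choices at each step. The colors missing at $y$ are its sinks, and reaching a sink colors one more edge. This is Vizing's fan argument.

If no sink can be reached, the classical remedy is to flip a two-colored path. Many such paths can be flipped together if their color pairs form a matching. However, a matching contains only a $\Theta(1/\Delta)$ fraction of all color pairs, so few edges may get the pair that they need.

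\paragraph{Flipping to create options} We do not aim the flips at particular edges. We draw a random matching of the colors and flip each of its two-colored components with a small probability $\eta$. This creates new arcs between random places of the digraph at $y$, and it breaks each old arc with probability at most $2\eta$. Suppose that $q/\poly(\log q)$ nodes have short paths to a sink. Then one such round connects the uncolored edge to them with probability $1/\poly(\log q)$, which is enough.

The difficulty is to build so large a set, which we call a \emph{funnel}. A funnel with $t$ nodes receives only about $\eta t$ new arcs per round, and $\eta$ must be small for its paths to survive. We therefore arrange that every new arc brings a whole funnel with it. If many nodes are tips of funnels of size $B$ and radius $L$, then one round gives them funnels of size $\Omega(\eta B^2)$ and radius $2L+1$. Starting from a large constant $B$, the size grows doubly exponentially and the losses are summable. This is why constant slack $s$ suffices. Once $B$ is polylogarithmic, we use these small funnels as building blocks for large funnels at the sinks.

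Fans at different vertices compete for the missing colors of common neighbors. To limit this, we place all uncolored edges at a set $Y$ in which each vertex has $O(\log n)$ neighbors.

\paragraph{Related Ideas} Deleting a sparse dominating set, coloring the rest through Euler partitions, and then reinserting the stars is an idea from the sequential algorithm of Bhattacharya et al.~\cite{BCC24}. Our \emph{forks} play the role of the u-fans of~\cite{GNK85,ABB25}. Assadi et al.~\cite{ABB26} also flip paths in preparation for later augmentations; they concentrate the color pairs that the uncolored edges need. As in~\cite{GG25}, we control many local conditions through an aggregate of second moments, and we give up a small fraction of the vertices in each step.

\section{Preliminaries}
\subsection{Basic Subroutines}
We use three deterministic NC subroutines.

\begin{lemma}[\textbf{MIS Lemma}~\cite{Lub86,ABI86,GG25}]\label{lem:mis}
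An MIS of a graph can be computed in NC. Hence so can a maximal pairwise disjoint subfamily of an explicitly listed family of sets.
\end{lemma}
An MIS of a graph of maximum degree $d$ contains at least a $1/(d+1)$ fraction of the vertices.

\begin{lemma}[\textbf{Set Balancing Lemma}~\cite{GG24}]\label{lem:disc}
Given $m\ge2$ subsets of a ground set, each of size at most $\mu$, we can compute in NC signs $\pm1$ for the elements such that the sum over each subset has absolute value $O(\sqrt{\mu\log m})$.
\end{lemma}

\begin{lemma}[\textbf{Euler Split Lemma}]\label{lem:euler}
The edges of a graph of maximum degree $d$ can be partitioned in NC into two graphs of maximum degree at most $d/2+1$.
\end{lemma}
\begin{proof}
Join a new vertex to all vertices of odd degree. Compute an Euler tour of each component~\cite{AV84}, starting at the new vertex when it is present, and assign the edges of each tour alternately to the two parts.
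\end{proof}

\subsection{Rounds, Tokens, and Fan Digraphs}\label{sec:fan}
We now fix the setting of Theorem~\ref{thm:ext}. The constant $s$ is sufficiently large, and $C$ is sufficiently large in terms of $s$. Implicit constants and exponents may depend on $s$. The palette is $\{0,\dots,q-1\}$, and $\ell=\lceil\log q\rceil$. Since $q\ge C$, we may assume that each of the finitely many $\poly(\ell)$ quantities below is much smaller than $q$.

The vertices of $Y$ are called \emph{centers}. We attach uncolored pendant edges until every center has degree exactly $q-s$, and we let $n$ count the new vertices too. Thus $\ell=O(\log n)$.

\paragraph{Rounds} An \emph{$\{a,b\}$-component} is a connected component of the graph on $V$ formed by the edges of colors $a$ and $b$. It is a path, an even cycle, or an isolated vertex. \emph{Flipping} it exchanges $a$ and $b$ on its edges. A \emph{round} chooses a matching $M$ on the palette and flips some components of the pairs in $M$. The coloring stays proper, and the set of colored edges does not change.

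\paragraph{Tokens} Each vertex marks $s$ of its missing colors as \emph{tokens}. When an $\{a,b\}$-component is flipped, tokens at its vertices change from $a$ to $b$ and from $b$ to $a$. So the tokens of a vertex are always $s$ distinct missing colors. A token of color $a$ or $b$ can only be at an end of its $\{a,b\}$-component, and an end misses both colors only if it is isolated. Therefore,
\begin{equation}\label{eq:two}
\text{an $\{a,b\}$-component carries at most two tokens with colors in $\{a,b\}$.}
\end{equation}

\paragraph{Fan digraphs} The \emph{fan digraph} of a center $y$ has the following nodes.
\begin{itemize}
\item There is one \emph{port} for each color. It is the edge of that color at $y$, if there is one. Otherwise it is a \emph{sink}.
\item There is one \emph{source} for each uncolored edge at $y$.
\end{itemize}
If $y$ has $k$ sources, then it has $k+s$ sinks. A node that is an edge $yz$ \emph{owns} the $s$ tokens of $z$. Each of these tokens gives an arc from that node to the port of the token's color. We call this color the color of the arc. Paths in the digraph are directed and simple.

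Nodes and tokens keep their identities in a round. In particular, the ports of colors $a$ and $b$ exchange colors when the $\{a,b\}$-component of $y$ is flipped. When we discuss a round, ``port $a$'' means the port that has color $a$ before the round. An arc of color $a$ is \emph{touched} if $\{a,b\}\in M$ for some $b$ and the $\{a,b\}$-component of $y$ or of the arc's token is flipped. An untouched arc is still present after the round.

An \emph{augmenting path} is a path from a source to a sink. \emph{Shifting} it gives each edge on the path the color of the next port. This colors the source and keeps the coloring proper.

\subsection{Random Rounds and Their Derandomization}
Fix a prime $P\in[q,2q]$. A \emph{random round of rate $\eta$}, where $\eta\le1/2$ is a power of two, makes the following independent choices.
\begin{itemize}
\item It draws uniform $\alpha\in\mathbb F_P\setminus\{0\}$ and $\gamma\in\mathbb F_P$.
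\item It draws $4$-wise independent uniform bits $\sigma(a)$ for the colors.
\item It draws $4$-wise independent bits of mean $\eta$, one for each component of each color pair.
\end{itemize}
For colors $a,b$, write $a\to b$ if $b=\alpha a+\gamma$ in $\mathbb F_P$, $\sigma(a)=0$, and $\sigma(b)=1$. These pairs form a matching $M$. We flip the components of pairs in $M$ whose bit is $1$. Each arc is touched with probability at most $2\eta$. All our rates are at least $1/\poly(n)$, so the standard construction from cubic polynomials~\cite{ABI86} gives a sample space of polynomial size. We call its points \emph{seeds}, and we can try all of them in parallel.

For $a\ne b$, $a'\ne b'$ and $(a,b)\ne(a',b')$, we have
\begin{equation}\label{eq:pair}
\Pr[a\to b]=\frac1{4P},\qquad \Pr[a\to b\text{ and }a'\to b']\le\frac1{16P(P-1)}.
\end{equation}
The second event is impossible unless the four colors are distinct.

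Let $A_M$ be the linear map on $\mathbb R^q$ that replaces the two coordinates of each pair in $M$ by their mean. If the coordinates of $x$ sum to zero, then
\begin{equation}\label{eq:avg}
\E\|A_Mx\|_2^2=\|x\|_2^2-\frac1{8P}\sum_{a,b}(x_a-x_b)^2=\Big(1-\frac q{4P}\Big)\|x\|_2^2\le\frac78\|x\|_2^2 .
\end{equation}

Fix a center $y$. A \emph{triple} consists of three tokens of the same color that are owned by nodes of its fan digraph. Consider a family of triples with distinct colors. For a triple of color $b$ and a color $a\ne b$, we \emph{designate} one of its tokens that lies outside the $\{a,b\}$-component of $y$. Such a token exists by~\eqref{eq:two}. Let $\mathcal E(a,b)$ be the event that $a\to b$, the $\{a,b\}$-component of the designated token is flipped, and that of $y$ is not. This event creates an arc from the owner of the designated token to port $a$.

\begin{lemma}[\textbf{Linking Lemma}]\label{lem:link}
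In a random round of rate $\eta$, the following hold.
\begin{enumerate}
\item Each event $\mathcal E(a,b)$ has the same probability $p\in[\frac{\eta}{16q},\frac{\eta}{4q}]$. Conditioned on one of these events, any other has probability at most $\frac{P}{P-1}p\le\frac{\eta}{2q}$.
\item Let $Q_1$ be a path that ends at the owner of the designated token and avoids port $a$. Let $Q_2$ be a path that starts at port $a$ and avoids port $b$. Suppose that they have at most $h$ arcs in total. Conditioned on $\mathcal E(a,b)$, the following holds with probability at least $1-2\eta h$. After the round, there is a path of at most $h+1$ arcs from the start of $Q_1$ to the end of $Q_2$ that uses only their nodes.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $p=\eta(1-\eta)/(4P)$. Two events that can occur together involve four distinct components, so the first item follows from~\eqref{eq:pair}.

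For the second item, condition also on $M$. An arc whose color is not $a$ or $b$ depends on at most two components, and these belong to another pair. So it is touched with conditional probability at most $2\eta$. Suppose that no such arc of $Q_1$ or $Q_2$ is touched.

All arcs of $Q_2$ are of this kind. So are all arcs of $Q_1$, except possibly one arc of color $b$. Ports $a$ and $b$ keep their colors, so that arc either persists or now enters port $a$. In both cases we reach port $a$ from the start of $Q_1$, and we continue along $Q_2$.
\end{proof}

The algorithm keeps a set of \emph{active} centers, each with some lists of objects. We will specify when an object is \emph{lost} in a round. Given the seed, this can always be checked in NC.

\begin{lemma}[\textbf{Selection Lemma}]\label{lem:select}
Suppose that each active center has at most three lists, and that a random round loses each object with probability at most $\eps$. We can find in NC a seed for which all but a $3\sqrt\eps$ fraction of the active centers lose at most a $\sqrt\eps$ fraction of each list.
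\end{lemma}
\begin{proof}
By Markov's inequality, a center fails this condition with probability at most $3\sqrt\eps$. Take the seed with the fewest failing centers.
\end{proof}
When we apply this lemma, we perform the round and deactivate the failing centers. Consider a sequence of applications with $\sum_i\sqrt{\eps_i}\le1/10$. At least $7/10$ of the centers stay active, and each of them keeps at least $9/10$ of each list.

\section{Edge Coloring}
\subsection{Outer Shell}
\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:ext}]
Let $K$ be a sufficiently large constant. If $\Delta<2K\log n$, apply Theorem~\ref{thm:ext} with $q=\Delta+C$, $Y=V$, and the empty coloring.

Otherwise, start with $Y_0=V$. Obtain $Y_{j+1}$ by applying Lemma~\ref{lem:disc} to the sets $N(v)\cap Y_j$ and keeping the vertices of sign $+1$. Write $x_j=\Delta/2^j$. As long as $x_j\ge K\log n$, every vertex $v$ satisfies
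\[
\Big|\,|N(v)\cap Y_j|-\deg(v)/2^j\,\Big|\le c\sqrt{x_j\log n},
\]
for a constant $c$ independent of $K$. Indeed, by induction the sets have size at most $2x_j$. A step halves the old error and adds $O(\sqrt{x_j\log n})$, while the bound shrinks only by a factor $\sqrt2$.

Stop when $x_j\in[K\log n,2K\log n)$, and set $Y=Y_j$. Every vertex has at most $4K\log n$ neighbors in $Y$. Every vertex of degree at least $\Delta/2$ has at least $(K/4)\log n\ge C+2$ of them. Hence $G-Y$ has maximum degree at most $\Delta-C-2$.

By Lemma~\ref{lem:euler}, split $G-Y$ into two graphs of maximum degree at most $\Delta'=\lfloor(\Delta-C)/2\rfloor$. Color them recursively and in parallel, with disjoint palettes. This uses at most $2(\Delta'+C)\le\Delta+C$ colors. Finish with Theorem~\ref{thm:ext}, for $q=\Delta+C$ and $D=O(\log n)$. The recursion has $O(\log n)$ levels and $O(n)$ calls.
\end{proof}

Theorem~\ref{thm:ext} follows from $D\cdot\poly(\log n)$ applications of the next lemma, with the tokens chosen anew each time. The rest of the paper proves this lemma.

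\begin{lemma}[\textbf{Core Lemma}]\label{lem:core}
In the setting of Section~\ref{sec:fan}, suppose that $\lambda>0$ edges are uncolored. We can compute in NC a proper partial coloring that colors all previously colored edges and at least $\lambda/(D\cdot\poly(\log n))$ more.
\end{lemma}

\subsection{Balancing the Tokens}
The \emph{multiplicity} of a center is the largest number of arcs entering one port of its fan digraph. A round at most doubles it.

\begin{lemma}[\textbf{Multiplicity Lemma}]\label{lem:mult}
We can compute in NC a sequence of rounds after which every center has multiplicity at most $\mu_0=O(\log^3n)$.
\end{lemma}
\begin{proof}
We first choose matchings $M_1,\dots,M_T$ that depend only on $q$. Let $J$ be the matrix with all entries $1/q$, and let $\Pi_j=A_{M_j}\cdots A_{M_1}$. Apply~\eqref{eq:avg} to the columns of $\Pi_{j-1}-J$. It shows that some seed gives $\|\Pi_j-J\|_F^2\le\frac78\|\Pi_{j-1}-J\|_F^2$. Thus, for some $T=O(\log q)$, all entries of $\Pi_T$ are at most $2/q$.

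Let $N_y(c)$ be the number of arcs of color $c$ at center $y$. These numbers sum to at most $sq$, so all entries of $\Pi_TN_y$ are at most $2s$.

Suppose that all counts are at most $2\mu$, and consider a matching $M$. For a center $y$ and a pair $\{a,b\}\in M$, each $\{a,b\}$-component contributes a number in $\{-2,\dots,2\}$ to $N_y(a)-N_y(b)$, by~\eqref{eq:two}. Flipping the component negates its contribution. For each $y$, each pair, and each nonzero value, form the set of components with that contribution. These sets have size at most $4\mu$. Apply Lemma~\ref{lem:disc} to all of them, and flip the components of sign $-1$. For every $y$, the new vector of counts differs from $A_MN_y$ by at most $c\sqrt{\mu\log n}$ in each entry, for a constant $c$.

Let $\mu_0=\max\{8s,16c^2T^2\log n\}$, and suppose that all counts are at most some $\mu\ge\mu_0$. Perform the round just described for $M_1,\dots,M_T$ in turn. Averaging does not increase the maximum norm, so the accumulated error is at most $Tc\sqrt{\mu\log n}\le\mu/4$. The counts therefore stay below $2\mu$, and at the end they are at most $2s+\mu/4\le\mu/2$. Starting from $\mu=q$, we need $O(\log q)$ such sweeps.
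\end{proof}

\section{Funnels and Forks}
A \emph{funnel} of radius $L$ is a set $F$ of ports with a \emph{tip} $x\in F$, such that every node of $F$ has a path to $x$ inside $F$ with at most $L$ arcs. We can shrink a funnel to any smaller positive size by deleting the nodes farthest from its tip.

A \emph{$(B,L)$-hub} is a triple together with three funnels whose tips are the owners of its tokens. These funnels must have radius $L$ and between $B/2$ and $B$ nodes. The \emph{footprint} of a hub of color $b$ consists of its funnels and port $b$. A \emph{$(B,L)$-supply} is a set of at least $q/4$ such hubs with distinct colors.

Every node has at most $s$ outgoing arcs. So it reaches at most $\Lambda(L)=s^{L+2}$ nodes within $L+1$ steps. Consequently, a port lies in at most $\Lambda(L)$ footprints of a $(B,L)$-supply. It also lies in at most $\Lambda(L)$ funnels of radius $L$ with distinct tips.

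\subsection{One Step of Growth}
\begin{lemma}[\textbf{Growth Lemma}]\label{lem:grow}
Suppose that a center has a $(B,L)$-supply, with $L\ge1$. Suppose that it also has at most $r$ disjoint funnels of radius $L'$, with $t$ nodes each, where $rtB\Lambda(L)\le q/8$. After a random round of rate $\eta$, we can compute in NC disjoint funnels with the same tips and with radius $L+L'+1$. Each of them has at least $\eta tB/2048$ nodes, except with probability at most
\[
\frac{520}{\eta t}+20\eta(L+L').
\]
\end{lemma}
\begin{proof}
Let $U$ be the union of the given funnels, and write $\Lambda=\Lambda(L)$. Ignore the hubs whose footprints meet $U$. There are at most $rt\Lambda\le q/8$ of them, so at least $q/8$ hubs remain. Consider the events $\mathcal E(a,b)$ for ports $a\in U$ and remaining hubs $b$, where we name each hub by its color.

Fix one of the given funnels $F$, and let $X$ count the events with $a\in F$ that occur. By the first item of Lemma~\ref{lem:link}, we have $\E X\ge\eta t/128$ and $\operatorname{Var}X\le\E X+(\E X)^2/(P-1)$. Chebyshev's inequality gives
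\[
\Pr[X<\E X/2]\le\frac4{\E X}+\frac4{P-1}\le\frac{520}{\eta t}.
\]

For an event $\mathcal E(a,b)$ with $a\in F$, let $W$ be the funnel of hub $b$ whose tip owns the designated token. Call the event \emph{spoiled} if it occurs and one of the following happens.
\begin{enumerate}
\item Another event $\mathcal E(a',b')$ with $a'\in U$ occurs, and the footprints of $b$ and $b'$ meet.
\item After the round, more than half of the nodes of $W$ have no path to the tip of $F$ inside $W\cup F$ with at most $L+L'+1$ arcs.
\end{enumerate}
We bound both probabilities conditioned on $\mathcal E(a,b)$. The footprint of $b$ has at most $4B$ nodes, so it meets at most $4B\Lambda$ footprints. The first case therefore has probability at most $rt\cdot4B\Lambda\cdot\eta/(2q)\le\eta/4$.

Next, $W$ avoids port $a$, and $F$ avoids port $b$. So the second item of Lemma~\ref{lem:link} applies to every node of $W$. By Markov's inequality, the second case has probability at most $4\eta(L+L')$.

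The expected number of spoiled events with $a\in F$ is thus at most $5\eta(L+L')\E X$. This number exceeds $\E X/4$ with probability at most $20\eta(L+L')$. Except with the probability in the statement, at least $\E X/4\ge\eta t/512$ events with $a\in F$ occur and are not spoiled.

Take the union of $F$ and the funnels $W$ of these events. The new funnel consists of the nodes that reach the tip of $F$ inside this union within $L+L'+1$ steps. The sets $W$ of unspoiled events are disjoint from each other and from $U$. Hence the new funnels are disjoint, and each unspoiled event contributes at least $B/4$ nodes.
\end{proof}

\subsection{Small Funnel Regime}
We first obtain funnels of a large constant size $B_0=2^{41}$.

\begin{lemma}[\textbf{Initial Funnels}]\label{lem:init}
Suppose that every active center has at most $q/100$ sources and multiplicity at most $\mu_0$. We can compute in NC a sequence of $O(\log\log n)$ rounds after which at least a $1/320$ fraction of the active centers have both of the following.
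\begin{itemize}
\item There is a $(B_0,1)$-supply with at least $0.9q$ hubs, whose funnels have exactly $B_0$ nodes.
\item At least a $1/80$ fraction of the sinks are tips of funnels with $B_0$ nodes and radius $1$.
\end{itemize}
\end{lemma}
\begin{proof}
In this proof we count only tokens that are owned by ports. Let $N_y(c)$ be the number of such tokens of color $c$ at center $y$. Its mean $m_y$ over the colors lies in $[0.9s,s]$ and is not changed by rounds. Define
\[
\Phi_y=\sum_c(N_y(c)-m_y)^2 .
\]
Call a color \emph{poor} if $N_y(c)<s/2$. There are at most $\Phi_y/(0.4s)^2$ poor colors.

\paragraph{Reducing the potential} Consider a random round of rate $1/2$, and condition on $M$. For $\{a,b\}\in M$, the new difference $Z$ between the two counts is a sum of pairwise independent terms of mean zero, one per component. By~\eqref{eq:two}, $\E Z^2\le2(N_y(a)+N_y(b))$. The pair contributes $Z^2/2$ more to the new potential $\Phi'_y$ than it would after exact averaging. Together with~\eqref{eq:avg}, this gives
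\[
\E\Phi'_y\le\tfrac78\Phi_y+sq .
\]
Initially $\Phi_y\le q\mu_0^2$. In each round, choose the seed that minimizes the average potential of the active centers. After $O(\log\mu_0)$ rounds, this average is at most $9sq$. Keep the centers with $\Phi_y\le18sq$, which are at least half of them. Each of these has at most $q/2$ poor colors.

\paragraph{The sinks} Perform one more random round of rate $1/2$, and consider a sink of color $a$. By~\eqref{eq:pair}, with probability at least $(q/2-1)/(4P)\ge1/20$ we have $a\to b$ for a color $b$ that is not poor. Condition on such an $M$.

Let $h\ge s/2-2$ be the number of counted tokens with colors in $\{a,b\}$ outside the component of $y$. Each of them ends up with the color of the sink with probability $1/2$. These events are pairwise independent for tokens in different components. By~\eqref{eq:two}, the number of tokens for which this happens has mean $h/2$ and variance at most $h/2$. So with probability at least $1/2$, it is at least $s/8\ge B_0$. The sink is then the tip of a funnel as required.

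The expected fraction of such sinks is at least $1/40$. Hence the fraction is at least $1/80$ with probability at least $1/80$. Moreover, $\E\Phi'_y<17sq$, so $\Phi'_y>3000sq$ has probability less than $1/160$. Some seed therefore gives both the required sinks and $\Phi'_y\le3000sq$ to at least a $1/160$ fraction of the kept centers. We use that seed.

\paragraph{The hubs} Such a center now has at most $q/100$ poor colors, since $s$ is large. Every port whose color is not poor is the tip of a funnel with $B_0$ nodes and radius $1$. The ports with poor colors own at most $sq/100$ tokens. A color that is not poor yields a hub unless at least $s/2-2\ge s/3$ of its tokens are among these. At most $3q/100$ colors fail in this way, so there are at least $0.9q$ hubs.
\end{proof}

\begin{lemma}[\textbf{Small Funnels}]\label{lem:small}
Suppose that every active center satisfies the conclusion of Lemma~\ref{lem:init}. There are parameters $\ell^{10}\le B\le\poly(\ell)$ and $L=O(\log\ell)$ for which we can compute in NC a sequence of $O(\log\log\ell)$ rounds, after which at least $7/10$ of the active centers have both of the following.
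\begin{itemize}
\item There is a $(B,L)$-supply with at least $0.8q$ hubs, whose funnels have exactly $B$ nodes.
\item At least a $1/100$ fraction of the sinks are tips of funnels with $B$ nodes and radius $L$.
\end{itemize}
\end{lemma}
\begin{proof}
Define
\[
B_i=2^{40}\cdot8^i\cdot2^{2^i},\qquad L_i=2^{i+1}-1,\qquad\eta_i=2^{-20}\cdot8^{-i}.
\]
Let $I$ be the least index with $B_I\ge\ell^{10}$, and set $B=B_I$ and $L=L_I$. Since $B_{i+1}\le B_i^2$, we have $B\le\poly(\ell)$ and $2^I=O(\log\ell)$. Hence $\Lambda(L)\le\poly(\ell)$, and $B_i^2\Lambda(L_i)\le q/8$ for all $i\le I$.

Each center keeps a list of hubs and a list of sinks. Before round $i$, all their funnels have $B_i$ nodes and radius $L_i$. Round $i$, for $0\le i<I$, has rate $\eta_i$. We apply Lemma~\ref{lem:grow} to each of these funnels separately, with $r=1$ and with the current hubs as the supply. Note that $2L_i+1=L_{i+1}$ and $\eta_iB_i^2/2048\ge B_{i+1}$. If the new funnel is large enough, we shrink it to $B_{i+1}$ nodes.

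A sink is lost if its new funnel is too small. A hub is lost if one of its three new funnels is too small, or if one of its three tokens changes color. Using $2^i\ge2i$, each object is lost with probability at most
\[
3\eta_i+3\Big(\frac{520}{\eta_iB_i}+40\eta_iL_i\Big)\le\eps_i:=2^{-9}\cdot4^{-i}.
\]
We have $\sum_i\sqrt{\eps_i}<1/10$, and we choose the seeds by Lemma~\ref{lem:select}. In particular, every active center has more than $0.8q$ hubs throughout, so the hubs always form a supply.
\end{proof}

\subsection{Forks}
A \emph{fork} is an object of one of two kinds.
\begin{itemize}
\item A \emph{closed} fork is an augmenting path with at most $\ell$ arcs.
\item An \emph{open} fork is a triple, together with a path of at most $\ell$ arcs from some source to each of its three owners. The three paths may overlap and may have no arcs.
\end{itemize}
The \emph{footprint} of a fork consists of the nodes on its paths and, if it is open, the port of its triple's color. It has at most $7\ell$ nodes. Open forks with disjoint footprints have distinct colors.

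\begin{lemma}[\textbf{Fork Lemma}]\label{lem:fork}
If a center has $k\ge1$ sources and multiplicity at most $\mu$, then we can compute in NC more than $k/(14\mu\ell)$ forks with disjoint footprints.
\end{lemma}
\begin{proof}
At most $ks^{\ell+1}=\poly(q)$ paths with at most $\ell$ arcs start at a source. So we can list all forks, and use Lemma~\ref{lem:mis} to find a maximal family with disjoint footprints. Let $U$ be the union of these footprints. It suffices to show that $\mu|U|>k/2$. Suppose otherwise.

Let $S_j$ be the set of nodes that are reachable from a source by a path of at most $j$ arcs that avoids $U$. Then $|S_0|\ge k/2$. Fix $j\le\ell$. By maximality, $S_j$ contains no sink, so exactly $s|S_j|$ arcs start in $S_j$. At most $\mu|U|\le|S_j|$ of them enter $U$. Again by maximality, no port outside $U$ is entered by three of them.

Hence $S_{j+1}$ contains at least $(s-1)|S_j|/2\ge2|S_j|$ ports. It follows that $S_{\ell+1}$ contains at least $2^{\ell+1}>q$ ports, a contradiction.
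\end{proof}

\subsection{Large Funnel Regime}
From now on, $\eta$ is the power of two in $(\ell^{-5}/2,\ell^{-5}]$.

\begin{lemma}[\textbf{Large Funnels}]\label{lem:large}
Suppose that every active center satisfies the conclusion of Lemma~\ref{lem:small}, has at least $\kappa\ge1$ sinks, and has a list of forks with disjoint footprints. We can compute in NC a sequence of at most $\ell$ rounds after which at least $7/10$ of the active centers have both of the following.
\begin{itemize}
\item At least $9/10$ of the listed forks are still forks.
\item There are $r'$ disjoint funnels whose tips are sinks, each with $t$ nodes and radius $2\ell^2$, where $r'\ge\kappa/\poly(\ell)$ and $r't\ge q/\poly(\ell)$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(L)\le\poly(\ell)$. Each funnel at a sink meets fewer than $B\Lambda$ of the others. By Lemma~\ref{lem:mis}, each center can select exactly $r=\lceil\kappa/(100B\Lambda)\rceil$ disjoint ones. Its three lists are these funnels, its hubs, and its forks.

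Before round $j=0,1,\dots$, each listed funnel has $t_j=2^jB$ nodes and radius $L+j(L+1)$. We perform round $j$, with rate $\eta$, as long as $rt_jB\Lambda\le q/8$. There are at most $\ell$ rounds, so the radius never exceeds $2\ell^2$. The objects are treated as follows.
\begin{itemize}
\item We apply Lemma~\ref{lem:grow} to all listed funnels of a center together. Since $\eta B/2048\ge2$, each one reaches $2t_j$ nodes except with probability $O(1/(\eta B)+\eta\ell^2)$. If it does, we shrink it to that size. Otherwise it is lost.
\item In each funnel of a hub, fix a tree of shortest paths to the tip. Delete the nodes whose tree path contains a touched arc. The hub is lost if one of its tokens changes color, or if more than $B/(2\ell)$ nodes are deleted from one of its funnels. By Markov's inequality, this has probability at most $3\eta+12\eta L\ell$. A hub that is never lost keeps at least $B/2$ nodes in each funnel.
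\item A fork is lost if an arc on its paths, or an arc given by its triple, is touched. This has probability $O(\eta\ell)$.
\end{itemize}
All these probabilities are at most some $\eps=O(\ell^{-3})$. Since $\ell\sqrt\eps\le1/10$, choosing the seeds by Lemma~\ref{lem:select} keeps $7/10$ of the centers and $9/10$ of each list. In particular, the hubs form a $(B,L)$-supply throughout. At the end, $r'\ge0.9r$, and the stopping rule gives $rt>q/(8B\Lambda)$.
\end{proof}

\subsection{Wrap Up}
\begin{proof}[Proof of Lemma~\ref{lem:core}]
Every uncolored edge is a source of some center. Hence there is a power of two $\kappa$ such that the centers whose number of sources is in $[\kappa,2\kappa)$ have at least $\lambda/(\ell+1)$ sources in total. Make these centers active, and apply Lemma~\ref{lem:mult}. We then distinguish two cases.
\begin{itemize}
\item If $\kappa\ge q/200$, compute forks by Lemma~\ref{lem:fork}, and regard each sink as a funnel with one node.
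\item If $\kappa<q/200$, apply Lemmas~\ref{lem:init} and~\ref{lem:small}. They use $O(\log\log n)$ rounds, so all multiplicities are still at most $\poly(\log n)$. Compute forks by Lemma~\ref{lem:fork}, and apply Lemma~\ref{lem:large}.
\end{itemize}
In both cases, a constant fraction of the centers remain active. Each of them has $f\ge\kappa/\poly(\log n)$ forks with disjoint footprints. It also has $r'\ge\kappa/\poly(\ell)$ disjoint funnels whose tips are sinks, each with $t$ nodes and radius $2\ell^2$, where $q/\poly(\ell)\le r't\le q$. The center keeps $m=\min\{f,r'\}$ of its forks.

\paragraph{The last round} Perform a random round of rate $\eta$. We claim that each kept fork yields an augmenting path with $O(\ell^2)$ arcs, with probability at least $1/\poly(\ell)$.

A closed fork is already such a path, and it is untouched with probability at least $1/2$. Next, consider an open fork of color $b$. Suppose first that $r'=1$ and that port $b$ lies in the funnel. Then $m=1$, and the fork and the funnel together already contain such a path. It too is untouched with probability at least $1/2$.

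Otherwise, call a port a \emph{target} of the fork if it lies in a funnel that avoids port $b$, and lies outside the fork's footprint. There are at least $r't/2-7\ell\ge r't/4$ targets. The events $\mathcal E(a,b)$ for the targets $a$ are mutually exclusive. Condition on one of them.

By the second item of Lemma~\ref{lem:link}, with probability $1-O(\eta\ell^2)\ge3/4$ there is a path with $O(\ell^2)$ arcs from a source to the tip of the funnel of $a$. This path stays inside the fork's footprint and that funnel. By the first item, the probability that the event of another kept fork occurs with a target in the same funnel is at most $mt\cdot\eta/(2q)\le1/4$. We accept the path if it exists and no such event occurs. So the fork yields a path with probability at least
\[
\frac{r't}4\cdot\frac{\eta}{16q}\cdot\frac12\ \ge\ \frac1{\poly(\ell)},
\]
as claimed. Choose the seed that maximizes the number of paths over all active centers. This gives at least $\lambda/\poly(\log n)$ augmenting paths.

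Each path lies in the footprint of its own fork together with at most one funnel, and no two paths are assigned the same funnel. Therefore each node of a fan digraph is on at most two paths.

\paragraph{Shifting the paths} A \emph{slot} is a pair $(z,c)$ such that color $c$ is missing at vertex $z$. The \emph{resources} of an augmenting path at $y$ are its edges of $G$, the slots of the tokens that give its arcs, and the slot at $y$ of its sink. A path has $O(\ell^2)$ resources.

An edge is used by at most two paths at each endpoint. A slot $(z,c)$ is used by at most two paths at each center adjacent to $z$, and by at most two paths at $z$. So each resource is used by $O(D)$ paths. By Lemma~\ref{lem:mis}, we can select an $\Omega(1/(D\ell^2))$ fraction of the paths with pairwise disjoint resources. We shift all of them simultaneously.

To check that the result is proper, consider a vertex $x$ and an edge at $x$ that receives a new color. This color is either the color of a slot at $x$, or the old color of another edge at $x$ on the same path. In the second case, that other edge is itself recolored. No slot and no edge passes on its color twice. Hence the new colors at $x$ are distinct from each other and from the colors of the unchanged edges.

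Each selected path colors a different source, so at least $\lambda/(D\cdot\poly(\log n))$ more edges are colored. Finally, the algorithm performs $\poly(\log n)$ rounds. For each round and each seed, it computes two-colored components, distances in digraphs of polynomial size, and sums, all of which are in NC. Together with Lemmas~\ref{lem:mis} and~\ref{lem:disc}, this gives polynomial work and $\poly(\log n)$ depth.
\end{proof}

\end{document}
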